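\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathcal E}
\newcommand{\Ker}{\mathcal K}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\RD}{{\rm RapDec}}

\title[Endpoint local smoothing for the wave equation]{Endpoint local smoothing estimate for the wave equation in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 42B37; Secondary 35L05}
\keywords{Local smoothing; wave equation; endpoint estimate; tangencies of spheres}

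\begin{document}

\begin{abstract}
We show that the half-wave operator on $\R^n$, $n\ge2$, gains a full $1/p$ derivatives upon integration in time, for every $\frac{2n}{n-1}<p<\infty$. This is the endpoint case of Sogge's local smoothing conjecture, and neither the gain nor the range of $p$ can be improved. It was previously known for $n\ge4$ and $p>2+\frac4{n-3}$. The proof removes the losses from the sharp local smoothing and square function inequalities by means of a new bound for tangencies of spheres.
\end{abstract}
\maketitle

\section{Introduction}

Consider the Cauchy problem
\begin{equation}\label{cauchy}
\begin{cases}(\partial_t^2-\Delta)u=0,\quad (x,t)\in\R^n\times\R,\\ u(\cdot,0)=f,\quad \partial_tu(\cdot,0)=g,\end{cases}
\end{equation}
with $n\ge2$. The regularity of $u$ is governed by the half-wave operator $U(t)=e^{it\sqrt{-\Delta}}$. For $2\le p<\infty$ and a fixed $t\neq0$, Peral \cite{Pe} and Miyachi \cite{Mi} proved the sharp bound
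\[
\|U(t)f\|_{L^p(\R^n)}\lesssim_t\|f\|_{L^p_{s_p}},\qquad s_p:=(n-1)\Big(\frac12-\frac1p\Big).
\]
Sogge \cite{So} discovered that part of this loss disappears after an integration in time.

\begin{conjecture}[Local smoothing conjecture]\label{conj}
If $p_c:=\frac{2n}{n-1}\le p<\infty$ and $\sigma<1/p$, then
\begin{equation}\label{LS}
\|U(t)f\|_{L^p(\R^n\times[1,2])}\lesssim\|f\|_{L^p_{s_p-\sigma}}.
\end{equation}
\end{conjecture}

After the work of Mockenhaupt--Seeger--Sogge \cite{MSS}, Wolff \cite{Wo} reached the conjectured gain for $n=2$ and large $p$. Bourgain--Demeter \cite{BD} reached it for
\[
p\ge p_*:=\tfrac{2(n+1)}{n-1},
\]
and Guth--Wang--Zhang \cite{GWZ} settled the case $n=2$. For $n\ge3$, Gao--Liu--Miao--Xi \cite{GLMX} used $k$-broad estimates to improve the gain below $p_*$. Gan--He--Li--Wu \cite{GHLW} and X.~Wang \cite{W1} then obtained every $\sigma<1/p$ for $p\ge2+\frac8{3n}+O(n^{-2})$. In October 2026, OpenAI \cite{OAI} proved Conjecture \ref{conj} in all dimensions; see \cite{W2} for an exposition.

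A wave that starts near a sphere and focuses at its center shows that $\sigma\le1/p$ is necessary. None of the results above reaches $\sigma=1/p$. In particular, the estimates of \cite{OAI} lose a power of the logarithm of the frequency at each finite $p>2$; compare the discussion in \cite{LL}. To our knowledge, the best endpoint result is that of Heo--Nazarov--Seeger \cite{HNS}, which requires $n\ge4$ and $p>2+\frac4{n-3}$. In dimensions two and three the endpoint was open for every finite $p$, as recorded in \cite{GHLW}. We prove it in the whole range.

\begin{theorem}\label{main}
Let $n\ge2$ and $\frac{2n}{n-1}<p<\infty$. Then \eqref{LS} holds with $\sigma=1/p$. More precisely, if $P_k$, $k\ge0$, are the inhomogeneous Littlewood--Paley projections, then
\begin{equation}\label{besov}
\|U(t)f\|_{L^p(\R^n\times[1,2])}\lesssim\Big(\sum_{k\ge0}2^{k(s_p-\frac1p)p}\|P_kf\|_p^p\Big)^{1/p}\lesssim\|f\|_{L^p_{s_p-1/p}}.
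\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
For the same $p$ and $s=\frac{n-1}2-\frac np$, the solution of \eqref{cauchy} satisfies
\[
\|u\|_{L^p(\R^n\times[-1,1])}\lesssim\|f\|_{L^p_s}+\|g\|_{L^p_{s-1}}.
\]
\end{corollary}

The range of $p$ is optimal. For $p<p_c$ the order $s_p-1/p$ is negative, and at $p=p_c$ the focusing wave produces a logarithmic divergence \cite[Proposition 8.1]{OAI}. Table \ref{tab} compares the results.

\begin{table}[ht]
\centering
\begin{tabular}{||l|l|l||}\hline
Source&Range&Gain\\ \hline
\cite{GLMX}&$n\ge3$, $p>2\frac{3n+5}{3n+1}$ ($n$ odd), $p>2\frac{3n+6}{3n+2}$ ($n$ even)&$\sigma<\frac2p-\frac12$\\ \hline
\cite{OAI}&$n\ge2$, $p\ge2+\frac2{n-1}$&$\sigma<\frac1p$\\ \hline
\cite{HNS}&$n\ge4$, $p>2+\frac4{n-3}$&$\sigma=\frac1p$\\ \hline
Theorem \ref{main}&$n\ge2$, $p>2+\frac2{n-1}$&$\sigma=\frac1p$\\ \hline
\end{tabular}
\medskip
\caption{Theorem \ref{main} and earlier estimates.}\label{tab}
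\end{table}

We use three known inequalities, stated in Section \ref{s2}: decoupling, the square function estimate for the cone, and local smoothing with an $\e$-loss. For $n=2$ and all $p>4$, and for $n\ge3$ and $p>p_*$, only the published papers \cite{BD,GWZ} are needed. The endpoint is already new in these cases. For $n\ge3$ and $p_c<p\le p_*$ we also use the main theorems of two preprints, which we quote without reproving them. They are \cite{OAI} and the square function estimate that Temur \cite{Te} deduced from statements in \cite{OAI}.

We now explain the difficulty. The focusing wave is extremal for all $p\ge p_c$ at once, so interpolation cannot remove a loss. Let $|f|\le1$, and normalize the wave $v$ with data $f$ at unit frequency so that $|v|\lesssim1$ at times $t\sim R$. The known estimates control $\{|v|>\lambda\}$ when $\lambda$ is a negative power of $R$, but lose too much when, say, $\lambda\sim1$. Each point of this set corresponds to a sphere along which $f$ carries an incoming wave. We must show that different spheres rarely use the same part of $f$. Spheres that cross transversally use orthogonal parts, so the problem lies with tangent spheres.

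As in \cite{HNS}, the critical configurations have about $r$ points in a ball of radius $r$. A tangency at distance $r$ occupies a fraction $r^{-(n-1)/2}$ of a sphere, so the total is negligible when $n\ge4$. This count just fails for $n=3$. For $n=2$, even Wolff's bound of about $r^{3/2}$ tangencies among $r$ circles \cite{Wo} allows every circle to be covered by tangencies.

Our proof has three parts. First, Lemma \ref{geo} gains a power of $r$ in this count, in every dimension. Its proof uses the high--low method of Guth--Solomon--Wang \cite{GSW} together with cone decoupling. Decoupling has been applied to circle tangencies in \cite{Wo,MO,Xie}, and high--low inequalities were iterated in phase space in \cite{CPZ}. Second, we measure the energy of the wave packets that pass near a set of points. We show that this energy is monotone in the scale, with constant exactly one, up to a summable error. Third, we apply the lossy inequalities only at a scale $\lambda^{-C}$, where they cost $\lambda^{-\e}$ instead of $R^\e$. This last step is in the spirit of Tao's $\e$-removal lemma \cite{Tao}. Bounds that mix $L^2$ energy with an $L^\infty$-type density also appear in \cite{GWZ,GHLW}.

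Sections \ref{s2} and \ref{s3} contain the preliminaries and the wave packet energy. Section \ref{s4} proves the tangency bound, Section \ref{s5} the local estimate, and Section \ref{s6} the monotonicity of the energy. Theorem \ref{main} is proved in Section \ref{s7}.

\smallskip
{\bf Notation.} We write $A\lesssim B$ if $A\le CB$. The constant may depend on $n$, on the exponents, on fixed cutoff functions and on an arbitrary $\e>0$, but never on $R$, $r$ or $\lambda$. A quantity is $\RD(r)$ if it is $O_N(r^{-N})$ for all $N$. Points of $\R^{n+1}$ are written $z=(x,t)$. We put $\langle u\rangle=1+|u|$ and ${\rm A}(1)=\{1/2\le|\xi|\le2\}$.

\section{Preliminaries}\label{s2}

\subsection{Sectors and kernels}
For $r\ge1$ let $\Theta_r$ be a maximal $r^{-1/2}$-separated subset of $S^{n-1}$, and put
\[
\omega_r=r^{-(n-1)/2},\qquad\text{so that }\#\Theta_r\sim\omega_r^{-1}.
\]
Take the usual smooth functions $\phi_\theta\ge0$, $\theta\in\Theta_r$, homogeneous of degree zero, with $\sum_\theta\phi_\theta^2=1$. They are supported where $|\xi/|\xi|-\theta|\le2r^{-1/2}$, and are $\gtrsim1$ where $|\xi/|\xi|-\theta|\le r^{-1/2}$. Let $\varphi_\theta=\beta\phi_\theta$, where $0\le\beta\le1$ is smooth, equals $1$ on ${\rm A}(1)$, and is supported in $\{1/4\le|\xi|\le4\}$.

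For $\theta\in S^{n-1}$ define a norm on $\R^{n+1}$ by
\[
\|(x,t)\|_{\theta,r}=|x\cdot\theta+t|+r^{-1/2}|x+t\theta|+r^{-1}|t|.
\]
Its unit ball is a light plank of dimensions $1\times r^{1/2}\times\dots\times r^{1/2}\times r$. The norm decreases as $r$ increases. Since $|\theta'\cdot(\theta-\theta')|=|\theta-\theta'|^2/2$, there is an absolute constant $C_0$ with
\begin{equation}\label{norms}
\|z\|_{\theta,r}\le C_0\|z\|_{\theta',r}\qquad\text{if }|\theta-\theta'|\le4r^{-1/2}.
\end{equation}

Call $m$ a \emph{$(\theta,r)$-symbol} if it is supported where $|\xi|\sim1$ and $|\xi/|\xi|-\theta|\lesssim r^{-1/2}$, and if $|(\theta\cdot\nabla)^j\partial^\alpha m|\lesssim_{j,\alpha}r^{|\alpha|/2}$. Examples are $\varphi_\theta$ and its products with $\varphi_{\theta'}$, where $\theta'\in\Theta_{r'}$ and $r'\le r$. Let $\Ker_m(\cdot,t)$ be the kernel of $U(t)m(D)$. Integration by parts gives
\begin{equation}\label{kernel}
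|\Ker_m(z)|\lesssim_N\omega_r\langle t/r\rangle^{2N}(1+\|z\|_{\theta,r})^{-N}.
\end{equation}
In particular $\|\Ker_m(\cdot,t)\|_1\lesssim1$ for $|t|\lesssim r$.

\subsection{Known inequalities}
In the next two theorems, $F_\theta$, $\theta\in\Theta_r$, are functions on $\R^{n+1}$ with Fourier support in
\begin{equation}\label{plank}
\big\{(\xi,\xi_{n+1}):\ \tfrac14\le|\xi|\le4,\ \ |\xi/|\xi|-\theta|\lesssim r^{-1/2},\ \ |\xi_{n+1}-|\xi||\lesssim r^{-1}\big\}.
\end{equation}

\begin{theorem}[\cite{BD}]\label{dec}
$\big\|\sum_\theta F_\theta\big\|_{p_*}\lesssim r^\e\big(\sum_\theta\|F_\theta\|_{p_*}^2\big)^{1/2}$.
\end{theorem}

\begin{theorem}[\cite{GWZ} for $n=2$; {\cite[Theorem 1]{Te}} for $n\ge3$]\label{sq}
\[
\Big\|\sum_\theta F_\theta\Big\|_{p_c}\lesssim r^\e\Big\|\Big(\sum_\theta|F_\theta|^2\Big)^{1/2}\Big\|_{p_c}.
\]
\end{theorem}

\begin{theorem}\label{lossy}
Let $p_0\in\{p_c,p_*\}$, $R\ge1$, and let $\widehat h$ be supported in $\{1/4\le|\xi|\le4\}$. Then
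\[
\|U(t)h\|_{L^{p_0}(\R^n\times[R/2,2R])}\lesssim R^{s_{p_0}+\e}\|h\|_{p_0}.
\]
\end{theorem}

Theorem \ref{lossy} is the rescaled form of \eqref{LS}. It is due to \cite{BD} for $p_0=p_*$. For $p_0=p_c$ it is due to \cite{GWZ} when $n=2$, and is contained in \cite[Theorem 1.2]{OAI} when $n\ge3$.

We fix three parameters that depend only on $n$. They are the constant $\gamma$ of Lemma \ref{geo}, the exponent $\tau=\gamma/(2n)$, and an integer $M$ with $M^\tau\ge2C_0$.

\section{Wave packet decomposition}\label{s3}

\subsection{Normalized waves}
Let $\psi$ be smooth and supported in ${\rm A}(1)$, let $R\ge1$, and let $f\in L^2$ satisfy $|f|\le1$. Put
\begin{equation}\label{v}
v(x,t)=\omega_R\,U(t)\psi(D)f(x),\qquad v_\theta=\varphi_\theta(D)v .
\end{equation}
For every $r$ and $t$,
\begin{equation}\label{planch}
v=\sum_{\theta\in\Theta_r}\varphi_\theta(D)v_\theta,\qquad\sum_{\theta\in\Theta_r}\|v_\theta(\cdot,t)\|_2^2\lesssim\omega_R^2\|f\|_2^2 .
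\end{equation}
From now on, $v$ is evaluated only at times in $[R/2,3R]$. A \emph{$\theta$-box of size $h$} is a set
\[
\{x:\ |(x-y)\cdot\theta|\le hr^{-1/2},\ |x-y|\le h\}.
\]

\begin{lemma}\label{amp}
Let $1\le r\le R$ and $\theta\in\Theta_r$.
\begin{enumerate}
\item[(a)] $|v|\lesssim1$ and $|v_\theta|\lesssim\omega_r$.
\item[(b)] If $h\ge1$ and $f(x')=0$ whenever $||x'-x|-t|\le h$, then $v(x,t)$ and $v_\theta(x,t)$ are $\RD(h)$.
\item[(c)] $\sum_{\theta\in\Theta_r}\int_B|v_\theta(x,t)|^2\ud x\lesssim r$ for each ball $B$ of radius $O(r)$.
\item[(d)] If $r^2\le R$ and $P$ is a $\theta$-box of size $h\in[r^{1/2},r]$, then $\int_P|v_\theta(x,t)|^2\ud x\lesssim hr^{-1/2}\omega_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\psi\varphi_\theta=\sum_{\nu\in\Theta_R}\psi\varphi_\theta\phi_\nu^2$. There are $O(\omega_r/\omega_R)$ nonzero terms, and each is a $(\nu,R)$-symbol. The same decomposition of $\psi$ has $O(1/\omega_R)$ terms. So (a) follows from \eqref{kernel}. The identity
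\[
|y|^2-t^2=|y+t\nu|^2-2t(y\cdot\nu+t)
\]
shows that $\|(y,t)\|_{\nu,R}\gtrsim h^{1/2}$ when $||y|-t|\ge h$. This gives (b).

For (c), restrict $f$ to the $Cr$-neighborhood of the sphere of radius $t$ about the center of $B$. This set has measure $O(rR^{n-1})$, so \eqref{planch} bounds the contribution of the restriction by $O(r)$. The rest of $f$ is negligible by (b).

For (d), write $v_\theta=\sum_{\nu\in\Theta_{h^2}}(\varphi_\nu\varphi_\theta)(D)v_\nu$. There are $O(\omega_rh^{n-1})$ nonzero terms, each of size $O(h^{1-n})$ by (a). Multiply by a Schwartz function adapted to $P$, with Fourier support in a small multiple of the dual box. As $|\nu-\theta|\lesssim r^{-1/2}$, the term with index $\nu$ keeps its Fourier support in a sector of aperture $O(1/h)$ about $\nu$. The terms are therefore almost orthogonal, and the integral is $\lesssim|P|\,\omega_rh^{1-n}\sim hr^{-1/2}\omega_r$.
\end{proof}

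\subsection{Comparing the energy at different scales}
Let $r\le R$. Let $X\subset\R^{n+1}$ be a finite set whose points have times within $r$ of $t_0$. For $\theta\in\Theta_r$ put
\[
\Pi_\theta(z)=\{x:\|(x,t_0)-z\|_{\theta,r}\le r^\tau\},\qquad\Lambda_\theta=\bigcup_{z\in X}\Pi_\theta(z).
\]
Thus $\Lambda_\theta$ contains the positions, at time $t_0$, of the wave packets in direction $\theta$ that pass near $X$. Define
\begin{equation}\label{w}
\begin{gathered}
g_\theta=\chi_{\Lambda_\theta}v_\theta(\cdot,t_0),\qquad\E_r(X,t_0)=\sum_{\theta\in\Theta_r}\|g_\theta\|_2^2,\\
w_\theta=U(t-t_0)\varphi_\theta(D)g_\theta,\qquad w=\sum_{\theta\in\Theta_r}w_\theta .
\end{gathered}
\end{equation}

\begin{lemma}\label{compare}
We have $v-w=\RD(r)$ on $X$. Moreover, suppose that $r'=r/M\ge1$, that $|t_0-t_0'|\le r$, and that the times of $X$ are within $r'$ of $t_0'$. Then
\[
\E_{r'}(X,t_0')\le\E_r(X,t_0)+\RD(r)\,\#X .
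\]
\end{lemma}

\begin{proof}
By \eqref{planch},
\begin{equation}\label{diff}
(v-w)(z)=\sum_\theta\int_{\R^n\setminus\Lambda_\theta}\Ker_{\varphi_\theta}(z-(x,t_0))\,v_\theta(x,t_0)\ud x .
\end{equation}
The first claim follows from \eqref{kernel} and Lemma \ref{amp}(a).

For $\theta'\in\Theta_{r'}$, let $\Lambda'_{\theta'}$ be the set used to define $\E_{r'}(X,t_0')$. Take $x'\in\Lambda'_{\theta'}$, and $z\in X$ with $\|(x',t_0')-z\|_{\theta',r'}\le r'^\tau$. If $\varphi_\theta\varphi_{\theta'}\not\equiv0$, then \eqref{norms} gives
\[
\|(x',t_0')-z\|_{\theta,r}\le\|(x',t_0')-z\|_{\theta,r'}\le C_0r'^\tau\le r^\tau/2 .
\]
Hence $\|(x',t_0')-(x,t_0)\|_{\theta,r}\ge r^\tau/2$ for all $x\notin\Lambda_\theta$. Applying $\varphi_{\theta'}(D)$ to \eqref{diff}, we find that $\varphi_{\theta'}(D)(v-w)=\RD(r)$ on $\Lambda'_{\theta'}\times\{t_0'\}$.

Now use $|a|^2\le|b|^2+2|a||a-b|$, together with $|v_{\theta'}|\lesssim1$ and $\sum_{\theta'}|\Lambda'_{\theta'}|\lesssim r^{O(1)}\#X$. This gives
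\[
\E_{r'}(X,t_0')\le\sum_{\theta'}\|\varphi_{\theta'}(D)w(\cdot,t_0')\|_2^2+\RD(r)\,\#X .
\]
Since $\sum\varphi_{\theta'}^2\le1$ and $\sum\varphi_\theta^2\le1$, Plancherel's theorem and Cauchy--Schwarz bound the sum by $\|w(\cdot,t_0)\|_2^2\le\sum_\theta\|g_\theta\|_2^2$.
\end{proof}

\section{A geometric lemma}\label{s4}

Think of $z=(x,t)$ as the sphere with center $x$ and radius $t$. Two spheres at distance about $r$ are nearly tangent in the direction $\theta$ when $\|z-z'\|_{\theta,r}$ is small.

\begin{lemma}\label{geo}
There is an absolute constant $\gamma\in(0,\frac1{100})$ with the following property. Let $X$ lie in a cube of side $O(r)$ in $\R^{n+1}$, with $\#X\le r^{5/4}$. For each $\theta\in\Theta_r$, let $\mathcal P_\theta$ be a family of mutually disjoint pairs $\{z,z'\}\subset X$ such that
\[
|t-t'|\ge r^{1-\gamma},\qquad\|z-z'\|_{\theta,r}\le r^\gamma .
\]
Then $\omega_r\sum_\theta\#\mathcal P_\theta\lesssim r^{-\gamma}\#X$.
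\end{lemma}

We may take $r$ large. Assuming that $\omega_r\sum_\theta\#\mathcal P_\theta\ge r^{-\gamma}\#X>0$, we will show that $\#X>r^{5/4}$. The idea is that the points of tangency, recorded together with their tangent lines, must spread out evenly at every scale.

Let $m$ be a large absolute integer, and put
\[
\rho=r^{-1/2},\qquad K=\rho^{-1/(20m)},\qquad\delta_i=\rho^{1/20}K^{-i}\quad(0\le i\le18m).
\]
In this section $A\lessapprox B$ means $A\lesssim\rho^{-C\gamma}B$, where $C$ may depend on $m$ but not on $\gamma$. We choose $\gamma$ small after $m$.

\subsection{Reduction to circles}
Assign to each unit vector the family $\mathcal P_\theta$ of a nearest $\theta\in\Theta_r$. By averaging, there is a great circle on which the mean size of these families is $\gtrsim r^{-\gamma}\#X$. Choose coordinates so that this circle is $(\cos\alpha,\sin\alpha,0,\dots,0)$ and the cube is centered at $0$. Map $(x,t)$ to $(x_1,x_2,t)/r\in\R^3$, and let $\mu$ be the image of the uniform probability measure on $X$. For $z\in\R^3$ put
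\[
y_z(\alpha)=z_1\cos\alpha+z_2\sin\alpha+z_3,\qquad\text{so that }y_z''+y_z=z_3 .
\]

Choose at random an angle $\alpha$ and a pair in its family, using the normalized product of $\mathrm d\alpha$ and counting measure. Let $\zeta,\zeta'\in\R^3$ be the images of the two points. The pairs in a family are disjoint, so for every arc $I$ and set $S$,
\begin{equation}\label{dom}
\PP(\alpha\in I,\ \zeta\in S)+\PP(\alpha\in I,\ \zeta'\in S)\lessapprox|I|\,\mu(S).
\end{equation}
By \eqref{norms} we also have
\begin{equation}\label{tang}
|y_\zeta(\alpha)-y_{\zeta'}(\alpha)|\lessapprox\rho^2,\qquad|y'_\zeta(\alpha)-y'_{\zeta'}(\alpha)|\lessapprox\rho .
\end{equation}
Conditioning on an event of probability $\gtrapprox1$ preserves \eqref{dom}. So, by pigeonholing, we may assume that $\zeta\in W$ and $\zeta'\in W'$ for fixed sets $W,W'$ with these properties:
\begin{itemize}
\item $|z_3-z_3'|\gtrapprox1$ for all $z\in W$ and $z'\in W'$;
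\item for each $i$, all grid cubes of side $\delta_i^2$ that meet $W$ have $\mu$-measure $\sim\mu_i$, for some number $\mu_i$.
\end{itemize}

Say that a statement holds \emph{typically} if it fails with probability $O(\rho^\gamma)$. For a discrete random variable $Y$, let $\pi(Y)$ denote the probability of the observed value. If $\Phi\ge0$ is a function on the set of values of $Y$, then $\mathbb E[\Phi(Y)/\pi(Y)]=\sum\Phi$. Therefore
\begin{equation}\label{typ}
\textstyle\sum\Phi\lessapprox1\quad\Longrightarrow\quad\Phi(Y)\lessapprox\pi(Y)\ \text{ typically}.
\end{equation}
In particular, if $Y'$ determines $Y$ up to $O(1)$ choices, then typically $\pi(Y')\lessapprox\pi(Y)$. To see this, let $\Phi$ be the largest probability of a compatible value of $Y'$.

Let $\lfloor u\rfloor_\delta$ be the largest multiple of $\delta$ not exceeding $u$. With $\alpha_0=\lfloor\alpha\rfloor_\delta$, define
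\[
T_\delta=\big(\alpha_0,\lfloor y_\zeta(\alpha_0)\rfloor_{\delta^2},\lfloor y'_\zeta(\alpha_0)\rfloor_\delta\big),\qquad
T_\delta^+=\big(\alpha_0,\lfloor y_\zeta(\alpha_0)\rfloor_{K^2\delta^2},\lfloor y'_\zeta(\alpha_0)\rfloor_\delta\big).
\]
We identify a value $T=(\alpha_0,y_0,y_1)$ of $T_\delta$ with the plank
\[
\{z:\ 0\le y_z(\alpha_0)-y_0<\delta^2,\ \ 0\le y_z'(\alpha_0)-y_1<\delta\}.
\]
Let $T^*$ be a large constant dilate of this plank. For $\delta\ge\rho^{19/20}$, \eqref{tang} and Taylor's formula show that $\zeta,\zeta'\in T_\delta^*$.

\subsection{One change of scale}
Fix $i\ge1$ and $\delta=\delta_i$, so that $K\delta=\delta_{i-1}$. We claim that typically
\begin{equation}\label{step}
\pi(T_\delta)\lessapprox K^{-2}\pi(T_\delta^+)\lessapprox K^{-4}\pi(T_{K\delta}).
\end{equation}

\smallskip\noindent{\bf Step 1: the second inequality.}
Let $Y=(T_{K\delta},\alpha_0,\lfloor y'_\zeta(\alpha_0)\rfloor_\delta)$. By Taylor's formula, $T_\delta^+$ determines $Y$ up to $O(1)$ choices. So it suffices to bound $\pi(Y)$. By \eqref{dom} and \eqref{tang}, a value $(T,\alpha_0,y_1)$ of $Y$ has probability
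\[
\lessapprox\delta\,\mu\{z\in T^*\cap W:\ |y_z'(\alpha_0)-y_1|\lesssim\delta\},
\]
and the same bound holds with $W'$ in place of $W$.

Let $z\in T^*\cap W$ and $z'\in T^*\cap W'$. On the arc of length $O(K\delta)$ belonging to $T$ we have $|y_z-y_{z'}|\lesssim\rho^{1/10}$, and hence $|y_z''-y_{z'}''|\gtrapprox1$. So only $\lessapprox1$ pairs $(\alpha_0,y_1)$ are compatible with both $z$ and $z'$. Multiplying the two bounds and summing, we get
\[
\sum_{\alpha_0,y_1}\PP\big(Y=(T,\alpha_0,y_1)\big)^2\lessapprox\delta^2\mu(T^*)^2 .
\]
Since $\sum_TK\delta\,\mu(T^*)\lesssim1$, it follows that
\[
\mathbb E\,\frac{\pi(Y)}{K\delta\,\mu(T_{K\delta}^*)}\lessapprox K^{-2}.
\]
By Markov's inequality and \eqref{typ}, typically $\pi(Y)\lessapprox K^{-2}\cdot K\delta\,\mu(T_{K\delta}^*)\lessapprox K^{-2}\pi(T_{K\delta})$.

\smallskip\noindent{\bf Step 2: a typical plank meets many cubes.}
Let $q,q'$ be the grid cubes of side $\delta^2$ that contain $\zeta,\zeta'$, and let $\delta_*=\max(\delta^2,\rho)$. By \eqref{tang}, $\zeta-\zeta'$ is within $\lessapprox\rho$ of the line spanned by $(-\cos\alpha,-\sin\alpha,1)$, and it has length $\gtrapprox1$. Thus $(q,q')$ confines $\alpha$ to an arc of length $\lessapprox\delta_*$. By \eqref{dom},
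\[
\pi(T_\delta,q,q')\lessapprox\delta_*\,\mu(q').
\]
Each of $(\alpha_0,q)$ and $(\alpha_0,q')$ determines $T_\delta$ up to $O(1)$ choices. Three applications of \eqref{typ} now show that typically
\[
\pi(T_\delta,q,q')\gtrapprox\frac{\pi(T_\delta,q)\,\pi(T_\delta,q')}{\pi(T_\delta)}\gtrapprox\frac{\delta\mu(q)\cdot\delta\mu(q')}{\pi(T_\delta)} .
\]
Here $\mu(q)\sim\mu_i$ and $\delta/\delta_*\ge\rho^{-1/20}$. Write $\mu_W$ for the restriction of $\mu$ to $W$. By \eqref{dom} we always have $\pi(T_\delta)\lessapprox\delta\mu_W(T_\delta)$. Therefore typically
\begin{equation}\label{rich}
\mu_W(T_\delta)\ge\rho^{-1/30}\mu_i .
\end{equation}

\smallskip\noindent{\bf Step 3: the first inequality.}
For $T=(\alpha_0,y_0,y_1)$ put
\[
\mu^+(T)=\int\Big\langle\frac{y_z(\alpha_0)-y_0}{K^2\delta^2}\Big\rangle^{-2}\Big\langle\frac{y'_z(\alpha_0)-y_1}{\delta}\Big\rangle^{-2}\ud\mu_W(z).
\]
Then $\mu^+(T_\delta)\sim\mu^+(T_\delta^+)$, and typically $\delta\mu^+(T_\delta^+)\lessapprox\pi(T_\delta^+)$ by \eqref{typ}. Let $\mathcal T$ be the set of planks with
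\[
\mu_W(T)\ge\rho^{-1/30}\mu_i\qquad\text{and}\qquad\mu_W(T)\ge C_1K^{-2}\mu^+(T),
\]
where $C_1$ is a large constant. If \eqref{rich} holds and $T_\delta\notin\mathcal T$, then $\pi(T_\delta)\lessapprox K^{-2}\delta\mu^+(T_\delta)$. So it remains to show that typically $T_\delta\notin\mathcal T$.

Let $\chi\ge0$ be an even Schwartz function that is at least $1$ on a large fixed interval, with $\widehat\chi$ supported in $[-1,1]$. Split it into real functions $\chi_{\rm hi}+\chi_{\rm lo}$, such that $\widehat\chi_{\rm hi}=0$ on $[-K^{-2},K^{-2}]$ and $|\chi_{\rm lo}(u)|\lesssim K^{-2}\langle u/K^2\rangle^{-2}$. Define
\[
F_T(z)=\chi_{\rm hi}\Big(\frac{y_z(\alpha_0)-y_0}{\delta^2}\Big)\chi\Big(\frac{y'_z(\alpha_0)-y_1}{\delta}\Big)\chi(z_3),\qquad F=\sum_{T\in\mathcal T}F_T .
\]
If $C_1$ is large enough, then $\int F_T\ud\mu_W\ge\mu_W(T)/2$ for $T\in\mathcal T$. Put $\Sigma=\sum_{T\in\mathcal T}\mu_W(T)$. The function $F$ has frequencies $O(\delta^{-2})$, and cubes of side $\delta^2$ have $\mu_W$-measure $O(\mu_i)$. Hence
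\begin{equation}\label{Sigma}
\Sigma^6\lesssim\int|F|^6\ud\mu_W\lesssim\mu_i\,\delta^{-6}\|F\|_6^6 .
\end{equation}

Let $F_{\alpha_0}$ be the sum of the $F_T$ with direction $\alpha_0$. Its Fourier support lies in the set of points
\[
a(\cos\alpha_0,\sin\alpha_0,1)+b(-\sin\alpha_0,\cos\alpha_0,0)+(0,0,c)
\]
with $(K\delta)^{-2}\le|a|\le\delta^{-2}$, $|b|\le\delta^{-1}$ and $|c|\le1$. Decompose smoothly into $O(\log K)$ dyadic ranges of the last frequency variable. After a dilation and possibly a reflection, each piece lies in a set \eqref{plank} in $\R^3$ of aperture $K^2\delta$. Each such set receives $O(K^2)$ directions $\alpha_0$. Theorem \ref{dec} with $n=2$ and H\"older's inequality give
\[
\|F\|_6^6\lessapprox K^{O(1)}\delta^{-2}\sum_{\alpha_0}\|F_{\alpha_0}\|_6^6\lesssim K^{O(1)}\delta\,\#\mathcal T .
\]
In the last step we used $\|F_{\alpha_0}\|_\infty\lesssim1$ and $\|F_T\|_1\lesssim\delta^3$. The exponent $O(1)$ is absolute.

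Since $\mu_i\#\mathcal T\le\rho^{1/30}\Sigma$, \eqref{Sigma} yields $(\delta\Sigma)^5\lessapprox K^{O(1)}\rho^{1/30}$. We fix $m$ so large that the right side is at most $\rho^{1/40}$. Then $\PP(T_\delta\in\mathcal T)\lessapprox\delta\Sigma\lessapprox\rho^{1/200}$. This proves \eqref{step} when $\gamma$ is small.

\subsection{Conclusion}
Let $\delta=\delta_{18m}=\rho^{19/20}$. Iterating \eqref{step}, we see that typically $\pi(T_\delta)\lessapprox K^{-72m}=\rho^{18/5}$. On the other hand, $T_\delta$ takes $O(\#X/\delta)$ values, so typically $\pi(T_\delta)\gtrapprox\delta/\#X$ by \eqref{typ}. For large $r$ these events have a common point. Thus $\#X\gtrapprox\rho^{-53/20}=r^{53/40}$. If $\gamma$ is small, this contradicts $\#X\le r^{5/4}$. Lemma \ref{geo} is proved. \qed

\section{A local estimate}\label{s5}

In this section we bound the number of large values in a cube by the energy of the wave packets that pass near them. The loss depends only on the size of the cube.

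\begin{proposition}\label{local}
Let $0<\lambda\le1$ and $r\ge C/\lambda$. Assume either that $p_0=p_*$ and $r\le R$, or that $p_0=p_c$ and $r^2\le R$. Let $X$ be a $1$-separated subset of a cube of side $r$ whose center has time $t_0$. If $|v|\ge\lambda$ on $X$, then
\[
\lambda^{p_0}\#X\lesssim r^\e\,\E_r(X,t_0).
\]
\end{proposition}

The case $p_0=p_c$ needs the following estimate for sums of planks.

\begin{lemma}\label{kak}
For $\theta\in\Theta_r$, let $\mu_\theta$ be a finite measure on $\R^n$. Suppose that $\mu_\theta(P)\lesssim hr^{-1/2}\omega_r$ for all $\theta$-boxes $P$ of size $h\in[r^{1/2},r]$. Put
\[
H(z)=\omega_r\sum_\theta\int(1+\|z-(y,0)\|_{\theta,r})^{-n-2}\ud\mu_\theta(y).
\]
Then $\int_{\R^{n+1}}H^{p_c/2}\lesssim r^\e\sum_\theta\mu_\theta(\R^n)$.
\end{lemma}

\begin{proof}
Write $p=p_c$, and let $c>0$ be small. The weight $(1+\|z\|_{\theta,r})^{-n-2}$ is dominated by a sum, over $k\in\Z^{n+1}$, of $\langle k\rangle^{-n-2}$ times the indicator of a translate of $\{\|z\|_{\theta,r}\le c\}$. The time component of the $k$th translation can be taken independent of $\theta$. The hypothesis survives a separate translation of each $\mu_\theta$. So by Minkowski's inequality we may replace the weight by the indicator of $\{\|z\|_{\theta,r}\le c\}$.

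These planks have diameter $O(r)$, so we may also assume that all the $\mu_\theta$ are supported in $\{|y|\le r\}$. After doubling $c$, we may assume that they are finite sums $\sum_ye_{\theta,y}\delta_y$ of point masses.

We have $|\Ker_{\varphi_\theta}(z)|\gtrsim\omega_r$ for $\|z\|_{\theta,r}\le2c$, because the phase is small there. With independent random signs, put
\[
G(z)=\sum_{\theta,y}\pm(e_{\theta,y}/\omega_r)^{1/2}\,\Ker_{\varphi_\theta}(z-(y,0)).
\]
This is a half-wave. Apply Theorem \ref{lossy} with $R=r^2$ to its data at time $-r^2$. Since $ps_p=1$, Khintchine's inequality on both sides gives
\begin{equation}\label{khin}
\int H^{p/2}\lesssim r^{2+\e}\int_{\R^n}S^{p/2},\qquad S(x):=\omega_r^{-1}\sum_\theta\int|\Ker_{\varphi_\theta}(x-y,-r^2)|^2\ud\mu_\theta(y).
\end{equation}

Split $\varphi_\theta=\sum_{\nu\in\Theta_{r^2}}\varphi_\theta\phi_\nu^2$, and write $\nu\sim\theta$ for the $O(\omega_r^{-1})$ nonzero terms. Define
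\[
W_\nu(x)=\langle|x-r^2\nu|/r\rangle^{-n-1},\qquad N_{\theta,\nu}(u)=\omega_r^{-1}\int\langle u-y\cdot\nu\rangle^{-2}\ud\mu_\theta(y).
\]
The points $r^2\nu$ are $r$-separated, so $\sum_\nu W_\nu\lesssim1$. By \eqref{kernel} at scale $r^2$ and Cauchy--Schwarz,
\[
S(x)\lesssim\omega_r^4\sum_\theta\sum_{\nu\sim\theta}W_\nu(x)\,N_{\theta,\nu}(x\cdot\nu-r^2).
\]
Each $\nu$ is related to $O(1)$ directions $\theta$. Apply Jensen's inequality and integrate, using $r^{n-1}=\omega_r^{-2}$ and $1\le p/2\le2$. We obtain
\begin{equation}\label{far}
\int S^{p/2}\lesssim\omega_r^{2p-2}\sum_\theta\sum_{\nu\sim\theta}\int_\R\big(N_{\theta,\nu}+N_{\theta,\nu}^2\big)\ud u .
\end{equation}
Clearly $\sum_{\nu\sim\theta}\int N_{\theta,\nu}\lesssim\omega_r^{-2}\mu_\theta(\R^n)$.

For the square we follow C\'ordoba \cite{Co}. We have
\[
\sum_{\nu\sim\theta}\int N_{\theta,\nu}^2\lesssim\omega_r^{-2}\iint\sum_{\nu\sim\theta}\langle(y-y')\cdot\nu\rangle^{-2}\ud\mu_\theta(y')\ud\mu_\theta(y).
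\]
Let $h\ge r^{1/2}$ be the least dyadic number for which $y'$ lies in the $\theta$-box of size $h$ about $y$. We claim that the inner sum is $O(\omega_r^{-1}r^{1/2}/h)$. This is trivial if $h\sim r^{1/2}$. Otherwise there are two cases.
\begin{itemize}
\item If $|(y-y')\cdot\theta|\ge Cr^{-1/2}|y-y'|$, then $|(y-y')\cdot\nu|\gtrsim hr^{-1/2}$ for all $\nu\sim\theta$.
\item If not, then $h\lesssim|y-y'|\le2r$. For $j\ge1$, the $\nu$ with $|(y-y')\cdot\nu|\le j$ lie in a band of width $O(j/h)$. They form a proportion $O(jr^{1/2}/h)$ of all $\nu\sim\theta$.
\end{itemize}
The claim follows in both cases.

The box of size $h$ has $\mu_\theta$-measure $O(hr^{-1/2}\omega_r)$. This remains true for $h>r$, since the part of the box in $\{|y|\le r\}$ is covered by $O(h/r)$ boxes of size $r$. So each of the $O(\log2r)$ values of $h$ contributes $O(1)$ to the integral in $y'$. Thus $\sum_{\nu\sim\theta}\int N_{\theta,\nu}^2\lesssim\log(2r)\,\omega_r^{-2}\mu_\theta(\R^n)$. Since $\omega_r^{2p-4}=r^{-2}$, the lemma follows from \eqref{khin} and \eqref{far}.
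\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Take $g_\theta$, $w_\theta$ and $w$ from \eqref{w}. By Lemma \ref{compare}, $|w|\ge\lambda/2$ on $X$. Let $\eta$ be a Schwartz function with $|\eta|\ge1$ on $[-1,1]$ and $\widehat\eta$ supported in $[-1,1]$. Put $F_\theta=\eta((t-t_0)/r)w_\theta$ and $F=\sum_\theta F_\theta$. Then $\widehat F_\theta$ is supported in \eqref{plank}. As $F$ has bounded frequencies,
\[
\lambda^{p_0}\#X\lesssim\|F\|_{p_0}^{p_0}.
\]

By \eqref{kernel} and Lemma \ref{amp}(a), $\|F_\theta\|_\infty\lesssim\omega_r$. Also $\|F_\theta\|_2^2\lesssim r\|g_\theta\|_2^2$. For $p_0=p_*$, Theorem \ref{dec} and H\"older's inequality give
\[
\|F\|_{p_*}^{p_*}\lesssim r^\e\omega_r^{1-p_*/2}\sum_\theta\|F_\theta\|_{p_*}^{p_*}\lesssim r^{1+\e}\omega_r^{p_*/2-1}\E_r(X,t_0)=r^\e\E_r(X,t_0).
\]
For $p_0=p_c$, we use \eqref{kernel} and Cauchy--Schwarz to get
\[
|F_\theta(z)|^2\lesssim\omega_r\int(1+\|z-(y,t_0)\|_{\theta,r})^{-n-2}|g_\theta(y)|^2\ud y .
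\]
By Lemma \ref{amp}(d), the measures $|g_\theta|^2\ud y$ satisfy the hypothesis of Lemma \ref{kak}. That lemma and Theorem \ref{sq} give $\|F\|_{p_c}^{p_c}\lesssim r^\e\E_r(X,t_0)$.
\end{proof}

\section{Almost monotonicity of the energy}\label{s6}

Let $0<\lambda\le1$, and let $X$ be a finite $1$-separated subset of $\R^n\times[R,2R]$ on which $|v|\ge\lambda$. We first check that $X$ is sparse enough for Lemma \ref{geo}.

Suppose that $C\lambda^{-30}\le r\le R$. For the points of $X$ in a cube of side $r$, the sets $\Lambda_\theta$ lie in a ball of radius $O(r)$. By Proposition \ref{local} with $p_0=p_*\le6$ and Lemma \ref{amp}(c), the number of these points is $O(\lambda^{-6}r^{1+\e})$. So, if $C$ is large,
\begin{equation}\label{sparse}
\#(X\cap Q)\le r^{5/4}\qquad\text{for every cube $Q$ of side }10r .
\end{equation}

Let $R_1$ be the largest power of $M$ not exceeding $R$. Choose $a$ uniformly at random in $[0,R_1)$. For each power $r\le R_1$ of $M$, let $\mathcal J_r$ be the partition of $\R$ into the intervals $a+r[j,j+1)$, $j\in\Z$. For an interval $J$, let $t_J$ be its center and let $X_J$ be the set of points of $X$ with time in $J$. Define
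\[
E(r)=\mathbb E_a\sum_{J\in\mathcal J_r}\E_r(X_J,t_J).
\]

\begin{proposition}\label{mono}
If $r$ is a power of $M$ with $C\lambda^{-30}\le r\le R_1$, then
\[
E(r/M)\le E(r)+O(r^{-\gamma/2}\#X).
\]
\end{proposition}

\begin{proof}
Let $J\in\mathcal J_r$, and let $J'$ run over its $M$ subintervals in $\mathcal J_{r/M}$. By Lemma \ref{compare},
\begin{equation}\label{child}
\E_{r/M}(X_{J'},t_{J'})\le\E_r(X_{J'},t_J)+\RD(r)\,\#X_{J'}.
\end{equation}
It remains to control the overlap of the sets $\Lambda_\theta(X_{J'})$ that define the energies on the right.

Call $z\in X$ \emph{marginal} if its time is within $r^{1-\gamma}$ of an endpoint of an interval in $\mathcal J_{r/M}$. The expected number of marginal points is $O(r^{-\gamma}\#X)$. For $\theta\in\Theta_r$, let $\mathcal P_\theta$ be a maximal family of disjoint pairs $\{z,z'\}\subset X$ with
\[
r^{1-\gamma}\le|t-t'|\le r,\qquad\|z-z'\|_{\theta,r}\le2r^\tau .
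\]
Each pair lies in one of a boundedly overlapping family of cubes of side $10r$. By \eqref{sparse}, Lemma \ref{geo} applies in each cube. Hence
\begin{equation}\label{pairs}
\omega_r\sum_\theta\#\mathcal P_\theta\lesssim r^{-\gamma}\#X .
\end{equation}
Let $X^\theta$ consist of the marginal points and the points that belong to a pair of $\mathcal P_\theta$.

Suppose that $z,z'$ belong to different sets $X_{J'}$ and that $\Pi_\theta(z)\cap\Pi_\theta(z')\ne\varnothing$. Then $\|z-z'\|_{\theta,r}\le2r^\tau$. If $|t-t'|<r^{1-\gamma}$, both points are marginal. Otherwise one of them belongs to a pair of $\mathcal P_\theta$, by maximality. Therefore
\[
\sum_{J'}\chi_{\Lambda_\theta(X_{J'})}\le\chi_{\Lambda_\theta(X_J)}+M\sum_{z\in X_J\cap X^\theta}\chi_{\Pi_\theta(z)} .
\]
We have $|\Pi_\theta(z)|\lesssim r^{n\tau}\omega_r^{-1}$ and $|v_\theta|\lesssim\omega_r$. Integrating against $|v_\theta(x,t_J)|^2$ and summing in $\theta$, we get
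\[
\sum_{J'}\E_r(X_{J'},t_J)\le\E_r(X_J,t_J)+Cr^{n\tau}\omega_r\sum_\theta\#(X_J\cap X^\theta).
\]
Now sum in $J$ and average in $a$. By \eqref{pairs} and the bound for marginal points, the total error is $O(r^{n\tau-\gamma}\#X)=O(r^{-\gamma/2}\#X)$. Together with \eqref{child}, this proves the proposition.
\end{proof}

\section{Proof of the main theorem}\label{s7}

We deduce Theorem \ref{main} from a level set estimate that is uniform in $R$.

\begin{proposition}\label{level}
Let $p_0\in\{p_c,p_*\}$, and let $v$ be as in \eqref{v}. For $0<\lambda\le1$ and $\e>0$,
\[
\big|\{(x,t)\in\R^n\times[R,2R]:|v(x,t)|>\lambda\}\big|\lesssim\lambda^{-p_0-\e}\,\omega_R^2\,\|f\|_2^2 .
\]
\end{proposition}

The choice $p_0=p_c$ gives the whole theorem. The choice $p_0=p_*$ gives the range $p>p_*$ using only the results of \cite{BD}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $p>p_0$. Since $|v|\lesssim1$, Proposition \ref{level} shows that $f\mapsto v$ is of restricted weak type $(q,q)$ for every finite $q>p_0$. Here the target measure is $\omega_R^{-2}\ud x\ud t$, and the constant is independent of $R$. By real interpolation,
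\begin{equation}\label{single}
\|U(t)\psi(D)f\|_{L^q(\R^n\times[R,2R])}\lesssim R^{s_q}\|f\|_q,\qquad p_0<q<\infty .
\end{equation}

It remains to add up the frequencies without loss. For related arguments, see \cite{HNS,PRS}. Let $\psi$ be the Littlewood--Paley symbol, so that $P_k=\psi(2^{-k}D)$ for $k\ge1$. Let $\mathbb E_j$ denote averaging over the dyadic cubes of side $2^{-j}$ in $\R^n\times[1,2)$. Define $S_kf$ to be equal, on each dyadic cube $Q$ of side $2^{-k}$, to
\[
2^{-k(n-1)/2}\sup_{(x,t)\in Q}|U(t)P_kf(x)| .
\]
Fix $q\in(p_0,p)$. Since $\psi$ in \eqref{single} is arbitrary, that estimate also holds for the space-time derivatives of the wave. Sobolev embedding on unit cubes and rescaling give
\begin{equation}\label{Sk}
\|S_kf\|_q\lesssim2^{-kn/q}\|f\|_q .
\end{equation}

Let $j\le k$, let $|f|\le1$, and let $Q$ be a dyadic cube of side $2^{-j}$ with center $(x_Q,t_Q)$. Let $f_1$ be the restriction of $f$ to the shell $||x-x_Q|-t_Q|\le C2^{-j}$, which has measure $O(2^{-j})$. By \eqref{Sk}, the mean of $S_kf_1$ over $Q$ is
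\[
\lesssim\big(2^{j(n+1)}2^{-kn}2^{-j}\big)^{1/q}=2^{-(k-j)n/q}.
\]
By Lemma \ref{amp}(b) and rescaling, $S_k(f-f_1)=\RD(2^{k-j})$ on $Q$. So the sublinear operator $\mathbb E_jS_k$ has norm $O(2^{-(k-j)n/q})$ on $L^\infty$. Interpolating with \eqref{Sk}, we obtain
\begin{equation}\label{gain}
\|\mathbb E_jS_kf\|_p\lesssim2^{-kn/p}2^{-c(k-j)}\|f\|_p,\qquad c=n\Big(\frac1q-\frac1p\Big)>0 .
\end{equation}

Put
\[
f_k=2^{k(s_p-1/p)}(P_{k-1}+P_k+P_{k+1})f,\qquad G_k=2^{kn/p}S_kf_k .
\]
Then $|U(t)P_kf|\le G_k$. We use Garsia's argument \cite{Ga}. Fix $N$, let $\Sigma_j=\sum_{1\le k\le j}G_k$, and let $\Sigma=\Sigma_N$. Then
\[
\Sigma^p\le p\sum_{k\le N}G_k\Sigma_k^{p-1}=p\sum_{j\le N}\big(\Sigma_j^{p-1}-\Sigma_{j-1}^{p-1}\big)\sum_{j\le k\le N}G_k .
\]
The factor in parentheses is nonnegative and is constant on dyadic cubes of side $2^{-j}$. So, after integration, we may replace $G_k$ by $\mathbb E_jG_k$. H\"older's inequality and \eqref{gain} give
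\[
\|\Sigma\|_p\le p\Big\|\sup_j\sum_{k\ge j}\mathbb E_jG_k\Big\|_p\le p\sum_{l\ge0}\Big(\sum_j\|\mathbb E_jG_{j+l}\|_p^p\Big)^{1/p}\lesssim\Big(\sum_k\|f_k\|_p^p\Big)^{1/p}.
\]
Let $N\to\infty$. The low frequency term $U(t)P_0f$ is harmless, since a compactly supported smooth cutoff of $e^{it|\xi|}$ has an integrable kernel, uniformly for $t\in[1,2]$. This proves the first inequality in \eqref{besov}. The second is the embedding $L^p_s\subset B^s_{p,p}$ for $p\ge2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{level}]
We may assume that $\e<\gamma/4$. Let $r_0$ be the least power of $M$ exceeding $C_\e\lambda^{-30/\gamma}$, where $C_\e$ is large.

If $r_0^2>R$, then Theorem \ref{lossy} and $|f|\le1$ give
\[
\|v\|_{L^{p_0}(\R^n\times[R,2R])}^{p_0}\lesssim R^\e\omega_R^2\|f\|_2^2\le r_0^{2\e}\omega_R^2\|f\|_2^2 .
\]
Chebyshev's inequality then gives the result, after renaming $\e$.

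Suppose now that $r_0^2\le R$. It suffices to bound $\#X$, where $X$ is any finite $1$-separated subset of the level set. For $J\in\mathcal J_{r_0}$, divide $\R^n\times J$ into cubes $Q$ of side $r_0$. For each $\theta$, the sets $\Lambda_\theta(X\cap Q)$ are contained in $\Lambda_\theta(X_J)$. They have bounded overlap, because each lies within $O(r_0)$ of the base of $Q$. Summing Proposition \ref{local} over $Q$ and $J$, we get
\[
\lambda^{p_0}\#X\lesssim r_0^\e E(r_0).
\]
By Proposition \ref{mono},
\[
E(r_0)\le E(R_1)+O(r_0^{-\gamma/2}\#X).
\]
Only $O(1)$ intervals of $\mathcal J_{R_1}$ meet $[R,2R]$, so $E(R_1)\lesssim\omega_R^2\|f\|_2^2$ by \eqref{planch}. Hence
\[
\lambda^{p_0}\#X\lesssim r_0^\e\,\omega_R^2\|f\|_2^2+r_0^{-\gamma/4}\#X .
\]
Since $p_0\le6$, we have $r_0^{-\gamma/4}\le C_\e^{-\gamma/4}\lambda^{p_0}$. If $C_\e$ is large, the last term can be absorbed into the left side. Finally $r_0^\e\lesssim\lambda^{-30\e/\gamma}$, and we rename $\e$.
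\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Since $s=s_p-1/p>0$, Theorem \ref{main} and scaling give, for $j\ge1$,
\[
\|U(t)f\|_{L^p(\R^n\times[2^{-j},2^{1-j}])}\lesssim2^{-j/p}\|(1-4^{-j}\Delta)^{s/2}f\|_p\lesssim2^{-j/p}\|f\|_{L^p_s}.
\]
Sum in $j$, and use complex conjugation for negative times. Apply the result to $f$ and to $|D|^{-1}(1-P_0)g$. The remaining term has the smooth, compactly supported symbol of $|D|^{-1}\sin(t|D|)P_0$.
\end{proof}

\begin{remark}
The estimate \eqref{single} concerns one dyadic range of times. The characterization of radial Fourier multipliers in \cite{HNS} rests on a weighted inequality over all dyadic ranges at once. We do not prove that inequality here, nor do we determine the exact logarithmic loss at $p=p_c$.
\end{remark}

\end{document}
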